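# Minimax Rates for Causal Panel Data Models with Weak Factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately the average effect on the treated can be estimated in a low-rank panel with staggered adoption when the factors may be arbitrarily weak. Under an overlap condition, with independent heteroskedastic errors, we find the minimax length of a confidence interval up to constants. The result holds for every aspect ratio of the panel and every size of the treated block up to that of the control block. If the numbers of control units, treated units, pre-treatment periods and post-treatment periods are all of order $n$, the rate for rank $R$ is $n^{-(R+1)/(2R+1)}$. In general, the rate available with known untreated means is attainable if and only if the number of treated cells is at most of the order of the square root of the size of the control block. The optimal estimator corrects a ridge regression for factors that are too weak to be estimated, using finitely many polynomial statistics.

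## 1 Introduction

Athey, Bayati, Doudchenko, Imbens and Khosravi (2021) proposed to estimate causal effects in panels by treating the untreated outcomes as a noisy low-rank matrix and imputing its missing entries. Their estimand is the average effect on the treated. Their theory concerns the Frobenius error of the imputed matrix, and they left confidence intervals as an open question.

Subsequent work has taken two routes. The first estimates the factors (Bai and Ng, 2021; Farias, Li and Peng, 2021; Agarwal et al., 2023; Yan and Wainwright, 2024; Choi and Yuan, 2026; Bordino, Berrett and Klopp, 2026). It gives precise inference, but needs the singular values to stand above the noise. A confounding factor below that level is invisible to principal components and can still dominate the standard error. The second route allows weak factors and gives sufficient conditions for normal inference (Arkhangelsky et al., 2021; Hirshberg, 2021), or treats the imputation error as a sensitivity parameter (Alexopoulos, 2026). To our knowledge, the best accuracy attainable without a strength assumption has not been determined.

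We determine it. Let $N_0$ units be never treated and $N_1$ be treated at some point. Let $T_0$ periods precede the first adoption, and let $T_1$ periods remain. For rank at most $R$ and noise level $\sigma$, the shortest uniformly valid interval has length of order $\sigma\rho_R$, where

$$
\rho_R=\frac1{\sqrt{N_1T_1}}+\frac1{(N_0T_0)^{1/4}}\left[\left(\frac{\sqrt{N_0T_0}}{N_1T_1}\right)^{\frac1{4R+2}}+\left(\frac1{N_1\wedge T_1}\right)^{\frac1{4R}}\right].\tag{1.1}
$$

The paper makes three contributions. First, we construct an estimator that attains (1.1). When many cells are treated, its error is polynomially smaller than $(N_0T_0)^{-1/4}$, the size of the confounding that an undetectable factor can produce. Second, we prove a matching lower bound, with no logarithmic gap. The rank therefore enters the exponent of the rate. Third, we obtain the boundary $N_1T_1\asymp\sqrt{N_0T_0}$ beyond which no method has error of order $(N_1T_1)^{-1/2}$ uniformly over factor strengths.

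## 2 Set Up

We observe $N$ units over $T$ periods. Unit $i$ is untreated through period $t_i$ and treated afterwards, so the treated cells are $\mathcal M=\{(i,t):t>t_i\}$. We see $Y_{it}(1)$ on $\mathcal M$ and $Y_{it}=Y_{it}(0)$ elsewhere. The estimand is

$$
\tau=\frac1{|\mathcal M|}\sum_{(i,t)\in\mathcal M}\big[Y_{it}(1)-Y_{it}(0)\big].
$$

The treated outcomes are unrestricted. The untreated outcomes satisfy $Y_{it}(0)=L_{it}+\varepsilon_{it}$. The adoption dates may depend on $L$ in any way but are independent of the errors, and we condition on both $L$ and the dates.

**Assumption 1.** The $\varepsilon_{it}$ are independent, and $\mathbb E e^{u\varepsilon_{it}}\le e^{\sigma^2u^2/2}$ for all real $u$.

This is the noise model of Athey et al. The variances are unknown and may differ across cells.

## 3 Patterns of Missing Data and Overlap

### 3.1 Staggered Adoption

The *control units* are the $N_0$ units with $t_i=T$. The *pre periods* are the first $T_0=\min_it_i$ periods, and the others are *post periods*. Put $N_1=N-N_0$ and $T_1=T-T_0$.

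**Assumption 2.** $1\le N_1\le N_0$, $\ 1\le T_1\le T_0$, and $|\mathcal M|\ge\gamma N_1T_1$.

Simultaneous adoption has $\gamma=1$. Evenly spread adoption dates have $\gamma\approx1/2$. The number of cohorts is unrestricted.

### 3.2 Horizontal and Vertical Overlap

Write $L_{\rm c}$ for the control rows of $L$, $L_{\rm pre}$ for its pre-period columns, and $A$ for the $N_0\times T_0$ block they share. Norms are Euclidean for vectors and spectral for matrices.

**Assumption 3.** $L$ has rank at most $R$. For every unit $i$ and every period $t$ there are weight vectors with

$$
L_{i\cdot}=\omega_i^\top L_{\rm c},\quad \|\omega_i\|\le\kappa/\sqrt{N_0},\qquad\qquad L_{\cdot t}=L_{\rm pre}\lambda_t,\quad \|\lambda_t\|\le\kappa/\sqrt{T_0}.
$$

The $\omega_i$ are the weights of a noiseless vertical (synthetic control) regression. The $\lambda_t$ are those of a noiseless horizontal regression, or bridge function (Imbens, Kallus and Mao, 2021). Together they give $L_{it}=\omega_i^\top A\lambda_t$.

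The assumption holds if $L=U\Sigma V^\top$, where $U$ and $V$ have bounded rows and their second-moment matrices over control units and pre periods have eigenvalues bounded away from zero. The $R\times R$ matrix $\Sigma$ is then arbitrary. Nothing is assumed about the singular values of $L$.

**Remark 3.1.** Some overlap condition is necessary. Let $N=T$ be even, let $L_{it}=\xi_i\mathbf 1\{t>T/2\}$ with independent uniform signs $\xi_i$, and let the $t_i$ be independent and uniform on $\{T/2,T\}$. The data carry no information about the signs of treated units, so every estimator of $L$ has expected mean squared error at least $1/4$.

Each such $L$ meets the hypotheses of Theorem 2 in the arXiv version of Athey et al., whose bound tends to zero. That theorem therefore needs a further assumption. The gap is in the proof of their Lemma 5, where a supremum of Rademacher sums is bounded as if its coefficients were all equal.

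## 4 The Moment-Corrected Ridge Estimator

Rescale so that $\sigma=1$. Transposing the panel and sorting by adoption date gives another staggered design, and preserves the assumptions and $\rho_R$. We may therefore assume $N_0\ge T_0$. Write

$$
n=N_0,\qquad d=T_0,\qquad s=(nd)^{1/4},\qquad\text{so that }\ \sqrt d\le s\le\sqrt n .
$$

Vectors indexed by pre periods are padded with zeros when viewed in $\mathbb R^T$.

**Corrected Gram matrices.** Assign each control unit independently and uniformly to one of $K=2R+2$ folds, labelled $0,\dots,2R+1$. Let $Y_k$ be $\sqrt K$ times the matrix of outcomes in fold $k$. Let $\hat\Lambda_k\in\mathbb R^T$ be the fixed point of the map

$$
\Phi(\Lambda)_t=\min_w\Big\{\|Y_k(\mathbf e_t-w)\|^2-\sum_jw_j^2\Lambda_j\Big\}.\tag{4.1}
$$

Here $\mathbf e_t$ is a coordinate vector, and $w$ ranges over vectors supported on the pre periods other than $t$ with $\|w\|\le2\kappa/\sqrt d$. For $d\ge8\kappa^2$ the map is a contraction in the maximum norm. Put $\hat G_k=Y_k^\top Y_k-\operatorname{diag}(\hat\Lambda_k)$. It estimates $G=L_{\rm c}^\top L_{\rm c}$.

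**Ridge regression.** Let $Z$ be the pre-period columns of $Y_0$, and let $z_t$ be column $t$ of $Y_0$. Let $\hat Q$ be the pre-period block of $\hat G_0$, with positive and negative parts $\hat Q_+$ and $\hat Q_-$. For post periods $t$ define

$$
S=\hat Q_++s^2I,\qquad D=S^{-1/2},\qquad\hat\lambda_t=S^{-1}Z^\top z_t .
$$

The preliminary imputation of $L_{it}$ is $Y_{i,\rm pre}\hat\lambda_t$.

**Rectangles.** Number the post periods backwards from $T$. The treated periods of unit $i$ become $\{1,\dots,T-t_i\}$. Binary expansion splits this set into dyadic intervals of distinct lengths, longest first. For each interval $J$ that occurs, let $I$ be the set of units whose expansion contains it. The rectangles $I\times J$ partition $\mathcal M$.

For one rectangle put

$$
\omega=\frac{\sqrt n}{|I|}\sum_{i\in I}\omega_i,\qquad\lambda=\frac{\sqrt d}{|J|}\sum_{t\in J}\lambda_t,\qquad\hat\lambda=\frac{\sqrt d}{|J|}\sum_{t\in J}\hat\lambda_t,\qquad B=AD .
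$$

Let $\ell$ be the projection of $s^{-1}S^{1/2}(\lambda-\hat\lambda)$ on the row space of $B$. The ridge regression leaves the bias

$$
\sum_{(i,t)\in I\times J}L_{i,\rm pre}(\lambda_t-\hat\lambda_t)=\frac{|I||J|}{s}\,m,\qquad m=\omega^\top B\ell.\tag{4.2}
$$

**Moments.** For any *triple* $\theta=(B,\omega,\ell)$ define $m(\theta)=\omega^\top B\ell$ and

$$
x=B\ell,\qquad y=B^\top\omega,\qquad M=B^\top B,\qquad g=B^\top x .
$$

Its *moments* are

$$
\mu^{xx}_j=\ell^\top M^{j+1}\ell,\quad\mu^{yy}_j=y^\top M^jy\quad(0\le j\le2R),\qquad\mu^{xy}_j=y^\top M^jg\quad(0\le j<2R).
$$

For the true triple these can be estimated by products of independent factors. Let $v=s^{-1}(\sqrt d\,\mathbf 1_J/|J|-\hat\lambda)\in\mathbb R^T$, so that $x=L_{\rm c}v$. Split $I$ into $I_1$ and $I_2$ by fair coin flips. For $k\ge1$ and $r=1,2$ put

$$
\hat M_k=D(\hat G_k)_{\rm pre,pre}D,\qquad\hat g_k=D(\hat G_kv)_{\rm pre},\qquad\hat y_r=\frac{2\sqrt n}{|I|}\,D\sum_{i\in I_r}Y_{i,\rm pre}^\top .
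$$

The estimates are

$$
\begin{aligned}
\hat\mu^{xx}_0&=v^\top\hat G_1v,&\hat\mu^{xx}_j&=\hat g_{2R}^\top\hat M_1\cdots\hat M_{j-1}\hat g_{2R+1}\quad(j\ge1),\\
\hat\mu^{yy}_j&=\hat y_1^\top\hat M_1\cdots\hat M_j\hat y_2,\qquad&\hat\mu^{xy}_j&=\hat y_1^\top\hat M_1\cdots\hat M_j\hat g_{2R+1}.
\end{aligned}
$$

**The estimator.** Put

$$
a=\frac{d^{1/4}}{\sqrt{|J|}},\qquad b=\frac{n^{1/4}}{\sqrt{|I|}},\qquad c=d^{-1/4},\qquad e_x=a,\qquad e_y=b+c\|y\|.
$$

Give a moment $\mu$ of type $xx$, $xy$ or $yy$ the *tolerance* $e_\mu=e_x^2$, $e_xe_y$ or $e_y^2$ respectively. Define

$$
\phi(\theta)=\max\Big\{1,\ \|B\|,\ \|\omega\|,\ \|\ell\|,\ \max_\mu\frac{|\hat\mu-\mu(\theta)|}{e_\mu(\theta)}\Big\}.
$$

Among triples with a diagonal $R\times R$ matrix $B$, choose $\hat\theta$ with $\phi(\hat\theta)\le2\inf\phi$. This is a search in dimension $3R$. With $\hat m_{IJ}=m(\hat\theta)$, the estimator is

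$$
\hat\tau=\frac1{|\mathcal M|}\Bigg[\sum_{(i,t)\in\mathcal M}\big(Y_{it}(1)-Y_{i,\rm pre}\hat\lambda_t\big)-\sum_{I\times J}\frac{|I||J|}{s}\,\hat m_{IJ}\Bigg].
$$

Its inputs are the upper bounds $R$, $\kappa$ and $\sigma$.

## 5 Theoretical Bounds for the Estimation Error

### 5.1 Main Result

For a given design, let $\mathcal P$ be the set of all distributions satisfying Assumptions 1 and 3.

**Theorem 1.** *Fix $R\ge1$, $\kappa\ge2R$, $\gamma\in(0,1]$ and $\alpha\in(0,1/2)$. There are positive constants $c_0,C_0,n_0$, depending only on these four numbers, such that the following hold for every design that satisfies Assumption 2 and has $N_0\wedge T_0\ge n_0$.*

*(i) Under every distribution in $\mathcal P$,*
$$\mathbb P\big(|\hat\tau-\tau|\le C_0\sigma\rho_R\big)\ge1-\alpha .$$

*(ii) Let $\mathcal C$ be any interval, possibly randomized, that covers $\tau$ with probability at least $1-\alpha$ throughout $\mathcal P$. Then*
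$$\sup_{\mathcal P}\mathbb E\,\operatorname{length}(\mathcal C)\ge c_0\sigma\rho_R .$$
*This remains true if $\mathcal P$ is restricted to independent $N(0,\sigma^2)$ errors and $\max_{i,t}|L_{it}|\le\sigma$.*

The proof is in the Appendix. Applying (ii) to intervals of fixed length shows that $\sigma\rho_R$ is also the minimax rate of point estimation, in probability.

**Interpretation of Theorem 1.** The first term of (1.1) is the noise in the missing outcomes. It would remain if $L$ were known, and we call it the oracle rate. Dividing (1.1) by it gives the following.

**Corollary 1.** *Along a sequence of designs as in Theorem 1, the oracle rate $\sigma(N_1T_1)^{-1/2}$ is attainable uniformly over $\mathcal P$ if and only if $N_1T_1=O(\sqrt{N_0T_0})$.*

The proof of Theorem 1 shows that the ridge regression alone has error of order $\sigma(N_1T_1)^{-1/2}+\sigma(N_0T_0)^{-1/4}$. It is therefore optimal in the regime of Corollary 1. Beyond that regime, the moment correction multiplies the second term by the bracket in (1.1).

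**Comparison with existing theory.** Yan and Wainwright (2024) and Bordino et al. (2026) prove local optimality of spectral methods when the factors can be estimated. Theorem 1 covers all factor strengths, and the least favorable factors are ones that cannot be estimated.

Synthetic difference-in-differences (Arkhangelsky et al., 2021) has the oracle rate under conditions that include $N_0\asymp T_0$ and $N_1T_1(N_1\vee T_1)\log^2N_0\ll N_0$. In our model the exact condition for such panels is $N_1T_1=O(N_0)$. Their theorem also gives normality and allows serial correlation, so the two results are not nested.

Zhu (2019) shows that a single missing entry cannot be estimated consistently under weak factors, in a class without overlap. Zhu (2019) and Armstrong, Weidner and Zeleneev (2022) obtain parametric rates for a regression coefficient regardless of factor strength. They use variation in the regressor that is not of low rank, which a block of treated cells lacks.

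**Remark 5.1 (sources of the techniques).** Estimating a functional by products of independent factors follows Robins et al. (2008) and Kong and Valiant (2018), and is related to self-avoiding walk statistics (Ding, Hopkins and Steurer, 2020). Exponents that depend on the number of components are known for finite mixtures (Heinrich and Kahn, 2018; Wu and Yang, 2020). The Gram correction is in the spirit of Loh and Wainwright (2012) and Zhang, Cai and Wu (2022). Reductions of staggered designs to blocks appear in Choi and Yuan (2026) and Yan and Wainwright (2024). The lower bound uses information percolation (Abbe and Boix-Adserà, 2020; Polyanskiy and Wu, 2020). The main new ingredients are Lemma 4 and the construction in §A.6.

## 6 Two Illustrations

### 6.1 Square Panels

Let $N_0,N_1,T_0,T_1$ all be of order $n$. Then

$$
\rho_R\asymp n^{-(R+1)/(2R+1)},
$$

which is $n^{-2/3}$ for one factor and $n^{-3/5}$ for two. The oracle rate is $n^{-1}$.

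Informally, the exponent arises as follows. A factor with singular value $\varsigma\ll\sqrt n$ cannot be seen in the control block, but can shift $\tau$ by $\varsigma/n$. It also leaves a trace in the controls' post-period means and in the treated units' pre-period means. After normalization, the product of these two vectors through the control block has mean $\pm\varsigma^3$ and noise of order $n$. So a single factor is exposed once $\varsigma\gg n^{1/3}$.

With $R$ factors, this product and the next $R-2$ longer ones can all vanish. The first informative product then has mean $\pm\varsigma^{2R+1}$ and noise of order $n^R$.

### 6.2 Thin and Fat Matrices

Other cases of (1.1) are as follows. Exchanging units and periods gives the corresponding rates for fat panels.

| Design | Minimax rate |
|---|---|
| One treated unit | $T_1^{-1/2}+(N_0T_0)^{-1/4}$ |
| One treated period | $N_1^{-1/2}+(N_0T_0)^{-1/4}$ |
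| $N_1\asymp N_0$, $T_1\asymp T_0$, $\ T\le N\le T^{1+1/R}$ | $(NT)^{-(R+1)/(4R+2)}$ |
| $N_1\asymp N_0$, $T_1\asymp T_0$, $\ N\ge T^{1+1/R}$ | $(NT)^{-1/4}\,T^{-1/(4R)}$ |

## 7 Generalizations

Additive unit and time effects can be absorbed in $L$, which replaces $R$ by $R+2$. We do not prove that this cost can be avoided. The lower bound applies to every larger model, including models with serially correlated errors or approximately low rank. The upper bound uses independence and exact low rank, and we leave those extensions open, along with growing $R$. The constant $C_0$ is not optimized, so the interval $\hat\tau\pm C_0\sigma\rho_R$ is optimal in rate but is not calibrated for small panels.

## 8 Conclusions

Under overlap, the average effect on the treated can be estimated without estimating the factors, at the rate (1.1) and no faster. With few treated cells, weak factors do not affect the rate. With many, they do, and each additional factor makes the rate slower.

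## Appendix: Proofs

Throughout, $\sigma=1$, and $C$ denotes constants that depend only on $(R,\kappa,\gamma,\alpha)$.

### A.1 Proof of Theorem 1(i)

**The folds.** Write $Y_k=L_k+E_k$ for signal plus noise. Let $U$ be an orthonormal basis of the column space of $L_{\rm c}$, with rows $u_i^\top$. For a control unit, Assumption 3 gives $u_i=U^\top\omega_i$, so $\|u_i\|\le\kappa/\sqrt n$. Hence

$$
\mathbb E\Big\|\sum_i\big(K\mathbf 1\{i\in\text{fold }k\}-1\big)u_iu_i^\top\Big\|_F^2\le K\kappa^4/n .
$$

By Markov's inequality, with probability at least $1-\alpha/2$,

$$
|u^\top(L_k^\top L_k-G)u'|\le Cn^{-1/2}\|L_{\rm c}u\|\,\|L_{\rm c}u'\|\qquad\text{for all }k,u,u'.\tag{A.1}
$$

We condition on such an assignment to folds. We take $n_0$ so large that $Cn^{-1/2}\le1/2$ in (A.1) and $d\ge8\kappa^2$.

**Notation.** Write $X=O_*(h)$ if $\mathbb E|X/h|^p\le C_p$ for every $p\ge1$. The scale $h$ may be random. Such bounds add by Minkowski's inequality and multiply by Hölder's inequality. We use four standard facts.

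1. A linear form in the errors with coefficient vector $u$ is $O_*(\|u\|)$.
2. A sum of at most $n$ independent centered $O_*(1)$ variables is $O_*(\sqrt n)$, by the Marcinkiewicz–Zygmund inequality.
3. If $u^\top X=O_*(h\|u\|)$ for every fixed $u$, then the projection of $X$ on a fixed subspace of dimension $r$ has norm $O_*(h\sqrt r)$.
4. If $E$ is an error matrix with at most $n$ rows and with $d\le n$ columns, then $\|E^\top E-\mathbb EE^\top E\|=O_*(\sqrt{nd})$. This follows from Bernstein's inequality on a $1/4$-net of the sphere, as in Vershynin (2018, §4.6).

The proof has four steps.

**Step 1.** The corrected Gram matrices are accurate in each fixed direction. Put $|u|_*^2=\|L_{\rm c}u\|^2+n\|u\|^2$.

**Lemma 1.** *Let $\Lambda_k$ be the diagonal of $\mathbb EE_k^\top E_k$. Then $\hat\Lambda_{k,t}-\Lambda_{k,t}=O_*(\sqrt n)$ for each $t$. For fixed $u,u'\in\mathbb R^T$,*
$$u^\top(\hat G_k-G)u'=O_*\big(n^{-1/2}|u|_*|u'|_*\big).$$

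**Step 2.** The ridge regression reduces the problem to a bounded triple, however large the singular values of $L$ are.

**Lemma 2.** *For any nonempty set $J$ of post periods, with $\nu=\sqrt{d/|J|}\ge1$,*
$$\|B\|=O_*(1),\qquad\|\ell\|=O_*(1),\qquad\|\hat\lambda\|=O_*(\nu).$$

**Step 3.** The moments are estimated within their tolerances.

**Lemma 3.** *For the true triple $\theta$ of a rectangle, $\hat\mu-\mu(\theta)=O_*(e_\mu(\theta))$ for every moment $\mu$.*

**Step 4.** The moments determine $m$ in a stable way. This step is deterministic.

**Lemma 4.** *Let $a,b,c,\delta>0$ satisfy*
$$c\le a,\qquad ab\le\delta^{2R+1},\qquad ac\le\delta^{2R}.$$
*Let $\theta,\theta'$ be triples whose matrices have rank at most $R$ and whose components all have norm at most $1$. Put $\eta=\|y\|\vee\|y'\|$, and form the tolerances from $e_x=a$ and $e_y=b+c\eta$. If $|\mu(\theta)-\mu(\theta')|\le e_\mu$ for every moment, then $|m(\theta)-m(\theta')|\le C\delta$.*

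*Proof of Theorem 1(i).* Fix a rectangle. Since $|J|\le d$, we have $c\le a$. Put

$$
\delta_{IJ}=(ab)^{\frac1{2R+1}}+(ac)^{\frac1{2R}}=\Big(\frac{\sqrt{nd}}{|I||J|}\Big)^{\frac1{4R+2}}+|J|^{-\frac1{4R}}.
$$

By the singular value decomposition, we may replace the true triple by a diagonal triple $\theta$ with the same $m$, $\|y\|$ and moments, and with no larger norms. Since $\|\omega\|\le\kappa$, Lemmas 2 and 3 give $\bar\phi:=2\phi(\theta)=O_*(1)$. Both $\theta$ and $\hat\theta$ have $\phi\le\bar\phi$.

Divide all three components of both triples by $\bar\phi$. This divides $m$ by $\bar\phi^3$, $\|y\|$ by $\bar\phi^2$, and each moment by at least $\bar\phi^4$. Lemma 4 then applies with $(a,b,c)$ multiplied by $\sqrt{2\bar\phi}$ and with $\delta=2\bar\phi\,\delta_{IJ}$. Writing $m_{IJ}$ for the true value of $m$, we obtain

$$
|\hat m_{IJ}-m_{IJ}|\le C\bar\phi^4\delta_{IJ}=O_*(\delta_{IJ}).
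$$

By (4.2),

$$
|\mathcal M|(\hat\tau-\tau)=\sum_{\mathcal M}\varepsilon_{it}-\sum_i\varepsilon_{i,\rm pre}\sum_{t>t_i}\hat\lambda_t+\sum_{I\times J}\frac{|I||J|}s(m_{IJ}-\hat m_{IJ}).\tag{A.2}
$$

The first sum is $O_*(\sqrt{|\mathcal M|})$. Lemma 2 gives $\|\sum_{t>t_i}\hat\lambda_t\|=O_*(\sqrt{T-t_i})$. The $\hat\lambda_t$ depend only on control units, so the second sum is also $O_*(\sqrt{|\mathcal M|})$.

For the third sum, let $\bar\delta$ be the bracket in (1.1). Both exponents in $\delta_{IJ}$ are at most $1/4$, so

$$
\delta_{IJ}\le\bar\delta\,\Big(\frac{N_1T_1}{|I||J|}\Big)^{1/4}.
$$

At most $T_1/2^l$ of the intervals $J$ have length $2^l$, and their sets $I$ are disjoint. Hölder's inequality gives

$$
\sum_{I\times J}(|I||J|)^{3/4}\le\sum_{l:\,2^l\le T_1}(T_12^{-l})^{1/4}(N_12^l)^{3/4}\le C(N_1T_1)^{3/4}.
$$

The third sum in (A.2) is therefore $O_*(N_1T_1\bar\delta/s)$. Since $|\mathcal M|\ge\gamma N_1T_1$, we obtain $\hat\tau-\tau=O_*(\rho_R)$. Markov's inequality at level $\alpha/2$ completes the proof. $\square$

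If the $\hat m_{IJ}$ are replaced by zero, the third sum is $O_*(|\mathcal M|/s)$, because $m_{IJ}=O_*(1)$. This gives the bound for the ridge regression stated in §5.

### A.2 Proof of Lemma 1

Drop the index $k$. Put $F=E^\top E-\operatorname{diag}(\Lambda)$, and let $P$ project on the column space of the fold's signal matrix $L$. For $u=\mathbf e_t-w$ with $w$ admissible in (4.1),

$$
\|Yu\|^2-\sum_jw_j^2\Lambda_j-\Lambda_t=\|Lu\|^2+2\langle Lu,PEu\rangle+u^\top Fu .
$$

The right side is at least $-\|PEu\|^2-|u^\top Fu|$.

Some admissible $w$ has $Lu=0$. For a post period, take $w=\lambda_t$. For a pre period, delete coordinate $t$ of $\lambda_t$ and divide by $1-(\lambda_t)_t\ge1/2$. Consequently

$$
|\Phi(\Lambda)_t-\Lambda_t|\le\zeta_t:=\sup_w\big(\|PEu\|^2+|u^\top Fu|\big).
$$

Every entry of $F$ is $O_*(\sqrt n)$, and $\|w\|\le2\kappa/\sqrt d$. Hence, uniformly in $w$,

$$
|u^\top Fu|\le|F_{tt}|+2\|w\|\|F_{{\rm pre},t}\|+\|w\|^2\|F_{\rm pre,pre}\|_F=O_*(\sqrt n),
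$$

$$
\|PEu\|\le\|PE\mathbf e_t\|+\|w\|\|PE_{\rm pre}\|_F=O_*(1).
$$

So $\zeta_t=O_*(\sqrt n)$.

Let $\Delta_t=|\hat\Lambda_t-\Lambda_t|$. The fixed-point equation gives $\Delta_t\le\zeta_t+(4\kappa^2/d)\max_{j\le d}\Delta_j$. Since $4\kappa^2/d\le1/2$, it follows that $\max_{j\le d}\Delta_j\le2\sum_{j\le d}\zeta_j$. Therefore

$$
\Delta_t\le\zeta_t+\frac{8\kappa^2}d\sum_{j\le d}\zeta_j=O_*(\sqrt n).
$$

For the second claim, restore the index and write

$$
\hat G_k-G=(L_k^\top L_k-G)+(L_k^\top E_k+E_k^\top L_k)+F+\operatorname{diag}(\Lambda_k-\hat\Lambda_k).
$$

We evaluate each term at $(u,u')$.

- The first is controlled by (A.1).
- The second is $O_*(\|L_{\rm c}u\|\|u'\|+\|u\|\|L_{\rm c}u'\|)$, by Fact 1.
- The third is $O_*(\sqrt n\|u\|\|u'\|)$, by Fact 2 applied to the rows.
- The fourth is at most $\sum_t|u_tu_t'|\Delta_t=O_*(\sqrt n\|u\|\|u'\|)$.

Each of these is $O_*(n^{-1/2}|u|_*|u'|_*)$. $\square$

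### A.3 Proof of Lemma 2

Write $Z=A_0+E$ for signal plus noise, and let $P$ project on the column space of $A_0$. Here $\hat\Lambda$ and $\Lambda$ denote diagonal matrices restricted to fold $0$ and the pre periods. By (4.1), $\hat\Lambda$ depends only on $Z$, and hence so does $S$.

Lemma 1 gives $\|\hat\Lambda-\Lambda\|\le\|\hat\Lambda-\Lambda\|_F=O_*(\sqrt{nd})$. With Facts 1 and 4, the matrix $\hat F=E^\top E-\hat\Lambda$ and the other noise terms satisfy

$$
\|\hat F\|=O_*(s^2),\qquad\|\hat\Lambda\|=O_*(n),\qquad\|PE\|=O_*(\sqrt d)=O_*(s).
$$

Since $\hat Q=A_0^\top A_0+A_0^\top E+E^\top A_0+\hat F$,

$$
\hat Q\succeq\tfrac12A_0^\top A_0-\big(2\|PE\|^2+\|\hat F\|\big)I .
$$

It follows that $\|\hat Q_-\|=O_*(s^2)$ and $\|A_0D\|=O_*(1)$. By (A.1), $A^\top A\preceq2A_0^\top A_0$, so $\|B\|=O_*(1)$.

Next write $(\sqrt d/|J|)\sum_{t\in J}z_t=A_0\lambda+\xi$. The vector $\xi$ is independent of $Z$ and has independent $C\nu$-sub-Gaussian entries. Then

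$$
s^{-1}S^{1/2}(\lambda-\hat\lambda)=s^{-1}D(S-Z^\top A_0)\lambda-\Psi\xi,\qquad\Psi=s^{-1}DZ^\top.\tag{A.3}
$$

We have $S-Z^\top A_0=s^2I+\hat Q_-+\hat F+A_0^\top PE$. Since $\|D\|\le1/s$ and $\|\lambda\|\le\kappa$, the first term on the right of (A.3) has norm $O_*(1)$.

Also $Z^\top Z\preceq S+\|\hat\Lambda\|I$. Hence

$$
\|\Psi\|^2\le s^{-2}\big(1+\|\hat\Lambda\|/s^2\big)=O_*(1/d).
$$

Apply Fact 3 conditionally on $Z$. It gives $\|\Psi\xi\|=O_*(\nu)$. The row space of $B$ has dimension at most $R$, so the projection of $\Psi\xi$ on it has norm $O_*(\nu/\sqrt d)=O_*(1)$. This proves $\|\ell\|=O_*(1)$.

Finally $\|sD\|\le1$, so (A.3) gives $\|\lambda-\hat\lambda\|=O_*(\nu)$. $\square$

### A.4 Proof of Lemma 3

Let $\omega^{(r)}=(2\sqrt n/|I|)\sum_{i\in I_r}\omega_i$. Then $\omega^{(r)}-\omega$ is a Rademacher sum of the vectors $\sqrt n\,\omega_i/|I|$, so its norm is $O_*(|I|^{-1/2})$.

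Condition on fold $0$ and on the coin flips. The two vectors $\hat y_r$ and the statistics from different folds are then independent. The conditional constants below are polynomials in $O_*(1)$ variables, so the resulting bounds also hold unconditionally.

Lemma 2 gives $\|x\|=O_*(1)$ and $\|v\|=O_*(\nu/s)$. Since $n/s^2=\sqrt{n/d}\ge1$, for $u\in\mathbb R^d$ we have

$$
|Du|_*^2=O_*\big(\sqrt{n/d}\,\|u\|^2\big),\qquad|v|_*^2=O_*\big(\sqrt{n/d}\;\nu^2\big).
$$

Note that $\nu=d^{1/4}e_x$. Lemma 1 now yields $\hat\mu_0^{xx}-\mu_0^{xx}=O_*(e_x^2)$ and, for fixed $u,u'$,

$$
u^\top(\hat M_k-M)u'=O_*\big(d^{-1/2}\|u\|\|u'\|\big),\qquad u^\top(\hat g_k-g)=O_*\big(d^{-1/4}e_x\|u\|\big).
$$

The difference $\hat y_r-y$ is $B^\top(\omega^{(r)}-\omega)$ plus a linear function of the errors. Therefore

$$
u^\top(\hat y_r-y)=O_*\Big(\big(|I|^{-1/2}+s^{-1}\sqrt{n/|I|}\big)\|u\|\Big)=O_*\big(d^{-1/4}e_y\|u\|\big).
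$$

By Fact 3, $\|\hat M_ku\|=O_*(\|u\|)$. By the same fact, $g$ and $\hat g_k$ have norm $O_*(d^{1/4}e_x)$, and $y$ and $\hat y_r$ have norm $O_*(d^{1/4}e_y)$.

Each remaining estimate has the form $\hat p^\top\hat M_1\cdots\hat M_j\hat q$ with independent factors. Let $e_p,e_q\in\{e_x,e_y\}$ be the scales of its two end vectors. Telescoping writes its error as

$$
(\hat p-p)^\top\hat M_1\cdots\hat M_j\hat q+\sum_{k=1}^jp^\top M^{k-1}(\hat M_k-M)\hat M_{k+1}\cdots\hat M_j\hat q+p^\top M^j(\hat q-q).
$$

In each term, condition on the factors to the right of the difference. The bounds above show that each term is $O_*(e_pe_q)$. $\square$

### A.5 Proof of Lemma 4

We may assume $\delta\le1/4$, since $|m|\le1$. We may also increase $b$ until $ab=\delta^{2R+1}$. Then $c\le b/\delta$, and so

$$
e_y\le b(1+\eta/\delta),\qquad e_y\le a+b.\tag{A.4}
$$

Let
$$H=\begin{pmatrix}0&B\\B^\top&0\end{pmatrix},$$
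and identify $\omega$ with $(\omega,0)$ and $\ell$ with $(0,\ell)$. Then $m=\langle\omega,H\ell\rangle$ and $\|y\|=\|H\omega\|$. For $2\le k\le4R+2$, each of $\langle\ell,H^k\ell\rangle$, $\langle\omega,H^k\ell\rangle$ and $\langle\omega,H^k\omega\rangle$ is either a moment or zero by parity. Primes denote the same objects for $\theta'$.

**Filters.** A *filter* is a pair $r=(f,h)$ of polynomials of degree at most $2R$, with coefficients in $[-1,1]$, of one of two types:

- *type $\ell$*: $f$ is even, $h$ is odd, and $f(0)=1$;
- *type $\omega$*: $h$ is even, $f$ is odd, and $h(0)=1$.

It has *order* $(p,q)$ if $\deg f\le p$ and $\deg h\le q$. Its vector in the triple $\theta$, and its cost, are

$$
\mathbf r=f(H/\delta)\ell+h(H/\delta)\omega,\qquad w(r)=e_x\sum_j|f_j|\delta^{-j}+e_y\sum_j|h_j|\delta^{-j}.
$$

Expanding in moments gives

$$
\big|\|H\mathbf r\|^2-\|H'\mathbf r'\|^2\big|\le w(r)^2.\tag{A.5}
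$$

If $r_1$ and $r_2$ have opposite types, then $\langle\mathbf r_1,H\mathbf r_2\rangle$ equals $m$ plus a linear combination of moments. Hence

$$
|m-m'|\le|\langle\mathbf r_1,H\mathbf r_2\rangle|+|\langle\mathbf r_1',H'\mathbf r_2'\rangle|+w(r_1)w(r_2).\tag{A.6}
$$

Let $\Pi$ project on the eigenvectors of $H$ whose eigenvalues exceed $\delta$ in modulus. Nonpositive powers of $H/\delta$ are contractions on the range of $\Pi$, and nonnegative powers are contractions on its kernel. In particular, every filter satisfies

$$
\|(I-\Pi)\mathbf r\|\le C,\qquad\|H(I-\Pi)\mathbf r\|\le C\delta.\tag{A.7}
$$

Call $r$ *exact* for $\theta$ if $\Pi\mathbf r=0$, and *balanced* if $\|H\mathbf r\|\le C\delta$. By (A.7), exact filters are balanced.

**Claim 1.** *Let $p,q\ge0$ be integers with $p+q=2R$. Each triple has either a balanced filter of order $(p-1,q-1)$, or exact filters of both types of order $(p,q)$.*

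Consider the vectors $\Pi(H/\delta)^j\ell$ for even $j\le p$ and $\Pi(H/\delta)^j\omega$ for odd $j\le q$. There are $R+1$ of them. They lie in the row space of $B$, so they satisfy a nontrivial linear relation. Scale the relation so that a coefficient of largest modulus equals $1$, and let $j_0$ be the power at which that coefficient occurs.

If $j_0=0$, the relation is an exact filter of type $\ell$.

If $j_0\ge1$, discard the terms with power below $j_0$ and lower the remaining powers by $j_0$. The result is a filter $r$ of order $(p-1,q-1)$. By the relation, $H\Pi\mathbf r$ is $\delta$ times a combination of the vectors $(H/\delta)^{j+1-j_0}\Pi\ell$ and $(H/\delta)^{j+1-j_0}\Pi\omega$ with $j<j_0$, with coefficients in $[-1,1]$. These powers are nonpositive, so $\|H\Pi\mathbf r\|\le C\delta$. By (A.7), $r$ is balanced.

Repeating the argument with the two parities exchanged, in the column space of $B$, proves the claim.

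**Claim 2.** *If $r$ has order $(p,q)$ and is balanced for at least one of the triples, then*
$$w(r)\le C\big(a\delta^{-p}+b\delta^{-q}\big).$$
*A term may be omitted when the corresponding polynomial is zero.*

The case $h=0$ is immediate. Otherwise take $p$ and $q$ to be the actual degrees, with $p=-\infty$ if $f=0$. If $a\le b$ or $p\ge q$, the claim follows from $e_y\le a+b$.

Suppose that $a>b$ and $p<q$, and that $r$ is balanced for $\theta$. Then $b^2\le\delta^3$. The moment $\mu_0^{yy}$ and (A.4) give

$$
\big|\|y\|^2-\|y'\|^2\big|\le e_y^2\le2\delta^3+\eta^2/2 .
$$

Hence $\eta\le2\|y\|+\delta$. Next,

$$
h_q(H/\delta)^qH\omega=H\mathbf r-\delta\sum_{j<q}(H/\delta)^{j+1}(f_j\ell+h_j\omega).
$$

Applying $(H/\delta)^{-q}\Pi$ gives $|h_q|\,\|\Pi H\omega\|\le C\delta$. Also $\|(I-\Pi)H\omega\|\le\delta$. Therefore $|h_q|\eta\le C\delta$. Using (A.4) and $\eta\le1$,

$$
e_y\sum_j|h_j|\delta^{-j}\le b(1+\eta/\delta)\big(|h_q|\delta^{-q}+C\delta^{1-q}\big)\le Cb\delta^{-q}.
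$$

This proves the claim.

**Completion of the proof.** The constant filters $(1,0)$ and $(0,1)$ have costs $a$ and $e_y\le a+b$, and their vectors have norm at most $1$. We use the following observation.

$(\ast)$ Suppose that $r$ is balanced for one triple, that $w(r)\le C\delta$, and that the constant filter $r_2$ of the opposite type satisfies $w(r)w(r_2)\le C\delta$. By (A.5), $r$ is balanced for both triples. Then (A.6) gives $|m-m'|\le C\delta$.

*Case $a>1$.* Claim 1 with $(p,q)=(0,2R)$ provides a balanced filter of type $\omega$ with $f=0$. Its cost is at most $Cb\delta^{-2R}=C\delta/a$, so $(\ast)$ applies.

*Case $b>1$.* Claim 1 with $(p,q)=(2R,0)$ provides a balanced filter of type $\ell$ with $h=0$. Its cost is at most $Ca\delta^{-2R}=C\delta/b$. Since $e_y\le2b$, again $(\ast)$ applies.

*Case $a,b\le1$.* Let $p$ be the largest integer in $[0,2R]$ with $a\le\delta^p$, and put $q=2R-p$. Set $a_*=a\delta^{-p}$ and $b_*=b\delta^{-q}$. Then $a_*b_*=\delta$, and both numbers lie in $[\delta,1]$.

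If either triple has a balanced filter of order $(p-1,q-1)$, its cost is at most $C\delta(a_*+b_*)\le C\delta$, and $(\ast)$ applies.

Otherwise Claim 1 gives a filter $r_1$ of type $\ell$ that is exact for $\theta$, and a filter $r_2$ of type $\omega$ that is exact for $\theta'$. Both have order $(p,q)$. Because $p$ and $q$ have the same parity, one of them has order $(p,q-1)$ and the other has order $(p-1,q)$. By Claim 2,

$$
w(r_1)w(r_2)\le C(a_*+\delta b_*)(\delta a_*+b_*)\le Ca_*b_*=C\delta .
$$

In $\theta$ we have $\Pi\mathbf r_1=0$, so (A.7) gives

$$
|\langle\mathbf r_1,H\mathbf r_2\rangle|=|\langle(I-\Pi)\mathbf r_1,H(I-\Pi)\mathbf r_2\rangle|\le C\delta .
$$

The same bound holds in $\theta'$, because $\Pi'\mathbf r_2'=0$. Now (A.6) completes the proof. $\square$

### A.6 Proof of Theorem 1(ii)

We use the Gaussian case of the main theorem of Abbe and Boix-Adserà (2020).

**Proposition 1 (information percolation).** *Let the vertices of a finite graph carry independent uniform signs $X_u$. On each edge $e=uv$, observe $\sqrt{q_e}X_uX_v+\zeta_e$, where the $\zeta_e$ are independent standard normal variables. Then, for any vertices $u$ and $v$, the quantity $\mathbb E\big[\mathbb E(X_uX_v\mid\text{observations})^2\big]$ is at most the probability that $u$ and $v$ are connected when each edge is open independently with probability $\mathbb E\tanh^2(q_e+\sqrt{q_e}\zeta_e)$.*

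Since $|\tanh z|\le1\wedge|z|$, each edge probability is at most $1\wedge2q_e$.

Take standard normal errors and $Y_{it}(1)=0$. Let $\bar\varepsilon$ be the mean error over $\mathcal M$, which is independent of the data. Put $\beta=\sqrt{N_0T_0}/(N_1T_1)$. We do not assume $N_0\ge T_0$ here.

**Few treated cells.** Suppose $\beta\ge1$. Then $\rho_R\le3(N_1T_1)^{-1/2}$. Under $L=0$ we have $\tau=-\bar\varepsilon$, whose density is at most $\sqrt{|\mathcal M|/2\pi}$. Coverage therefore forces

$$
\mathbb E\operatorname{length}(\mathcal C)\ge(1-\alpha)\sqrt{2\pi/|\mathcal M|}\ge c_0\rho_R .
$$

**A chain of weak factors.** Suppose now that $\beta<1$. For a small constant $\epsilon\in(0,1/2)$, put

$$
w=\epsilon\max\Big\{\beta^{\frac1{4R+2}},\ (N_1\wedge T_1)^{-\frac1{4R}}\Big\}\le\epsilon,\qquad2h^2=\frac{w^2}{\sqrt{N_0T_0}} .
$$

Then $h\ge\epsilon\rho_R/(3\sqrt2)$ and $h\le1$.

By Assumption 2, at least $\gamma N_1/2$ units are treated for at least $\gamma T_1/2$ periods. Let $I_{R+1}$ be the set of these units, and let $J_0$ be the last $\lceil\gamma T_1/2\rceil$ periods. Thus $I_{R+1}\times J_0\subseteq\mathcal M$. Choose disjoint sets $I_1,\dots,I_R$ of $\lfloor N_0/R\rfloor$ control units each, and disjoint sets $J_1,\dots,J_R$ of $\lfloor T_0/R\rfloor$ pre periods each.

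Define a matrix $\Gamma$ with rows $1,\dots,R+1$ and columns $0,\dots,R$ by

$$
\Gamma_{k,k-1}=\Gamma_{k,k}=1\quad(k\le R),\qquad\Gamma_{R+1,R}=1,\qquad\Gamma_{R+1,0}=(-1)^{R-1},
$$

with all other entries zero. Its last row is an alternating sum of the other rows, and column $0$ is an alternating sum of the other columns. So $\Gamma$ has rank $R$.

Give independent uniform signs to the units in $I_1,\dots,I_R$ and to the periods in $J_1,\dots,J_R$. Give one common sign $X_\infty$ to all units in $I_{R+1}$, and one common sign $X_0$ to all periods in $J_0$. Set

$$
L_{it}=h\,X_iX_t\,\Gamma_{kj}\qquad(i\in I_k,\ t\in J_j),
$$

and $L_{it}=0$ elsewhere.

Every row of $L$ is a signed sum of at most $R$ signed averages over the sets $I_1,\dots,I_R$. Its weights have norm at most $(R/\lfloor N_0/R\rfloor)^{1/2}\le2R/\sqrt{N_0}$. The same holds for columns. Thus every realization of $L$ satisfies Assumption 3.

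With $\vartheta=(-1)^{R}X_0X_\infty$, the estimand is

$$
\tau=\vartheta\bar h-\bar\varepsilon,\qquad\bar h=h\,\frac{|I_{R+1}||J_0|}{|\mathcal M|}\ge\frac{\gamma^2h}4 .
$$

**The data do not reveal $\vartheta$.** Cells with $L_{it}=0$ are uninformative. By sufficiency, we may sum each row of $I_1$ over $J_0$ and each column of $J_R$ over $I_{R+1}$. This gives the model of Proposition 1 on the layered graph

$$
0\;-\;I_1\;-\;J_1\;-\;I_2\;-\;\cdots\;-\;I_R\;-\;J_R\;-\;\infty,
$$

in which consecutive layers are completely joined. Edges at $0$ have $q_e\le T_1h^2$, and edges at $\infty$ have $q_e\le N_1h^2$. All other edges have $q_e=h^2$.

A simple path from $0$ to $\infty$ visits $k$ units and $k$ periods for some $k\ge R$, and it uses $2k-1$ interior edges. There are at most $(N_0T_0)^k$ such paths. Moreover,

$$
\sum_{k\ge R}(N_0T_0)^k(2h^2)^{2k-1}\le2\sqrt{N_0T_0}\;w^{4R-2}.
$$

By a union bound, the probability that $0$ and $\infty$ are connected is at most

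$$
2\sqrt{N_0T_0}\,w^{4R-2}\,(1\wedge2T_1h^2)(1\wedge2N_1h^2)\le2\min\Big\{\frac{w^{4R+2}}\beta,\ (N_1\wedge T_1)\,w^{4R}\Big\}\le2\epsilon^{4R}.
$$

The total variation distance between the laws of the data given $\vartheta=1$ and given $\vartheta=-1$ equals $\mathbb E|\mathbb E(\vartheta\mid\text{data})|$. By Proposition 1 it is at most $\sqrt2\,\epsilon^{2R}$. Choose $\epsilon$ so that this is at most $(1-2\alpha)/2$.

**Conclusion.** Given $\vartheta=1$, the interval $\mathcal C$ contains $\bar h-\bar\varepsilon$ with probability at least $1-\alpha$. Given $\vartheta=-1$, it contains $-\bar h-\bar\varepsilon$ with probability at least $1-\alpha$. Since $\bar\varepsilon$ is independent of $\vartheta$ and the data, the total variation bound transfers the second statement to $\vartheta=1$ with a loss of at most $(1-2\alpha)/2$.

So, given $\vartheta=1$, the interval contains both points with probability at least $(1-2\alpha)/2$. Its expected length under the prior is then at least $(1-2\alpha)\bar h\ge c_0\rho_R$. Some realization of $L$ attains this bound. $\square$
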